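\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\Rst}{{\mathbb R}}
\newcommand{\Zst}{{\mathbb Z}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\Gc}{{\mathcal G}}
\newcommand{\Xc}{{\mathcal X}}
\newcommand{\Pc}{{\mathcal P}}
\newcommand{\stft}{{\mathcal V}}
\newcommand{\Ssp}{{\boldsymbol S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{rem}{Remark}
\newtheorem{definition}{Definition}

\title[Concentration bounds for phase-space multipliers]
{Concentration bounds of optimal order for phase-space multipliers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{42B10, 42C40, 42B35, 22E27}
\keywords{Uncertainty principle, localization operator, Nazarov's inequality,
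short-time Fourier transform, wavelet transform, coorbit theory}

\begin{document}
\begin{abstract}
We show that the phase-space multiplier associated with a set of measure $s$
has norm at most $1-C^{-1}\exp(-Cs^{1/d})$, where $2d$ is the dimension of
phase-space and $C$ depends only on $d$. The set and the window are arbitrary.
This holds for the short-time Fourier transform, where the exponent is optimal
in every dimension, for square-integrable representations of nilpotent Lie
groups, and for analytic wavelets and shearlets. By a related argument we prove
Jaming's conjecture on the higher-dimensional Nazarov inequality in the plane,
and improve the known exponent in all higher dimensions.
\end{abstract}
\maketitle

\section{Introduction}
A phase-space representation describes a vector through its correlations with
the translates of a fixed window. One is given a unitary, possibly projective,
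representation $\pi$ of a locally compact group $\Gc$ on a Hilbert space $\HH$
and a unit vector $g\in\HH$, and one considers the transform
$V_gf(x)=\ip{f}{\pi(x)g}$. In the cases of interest the left Haar measure can be
normalized so that $V_g:\HH\to L^2(\Gc)$ is an isometry, and we do so throughout
this introduction. The short-time Fourier transform, the wavelet transform and
the shearlet transform are of this form, and size conditions on $V_gf$ define
the corresponding coorbit spaces \cite{fegr89}.

A region $\Omega\subseteq\Gc$ acts on $\HH$ through the \emph{phase-space
multiplier}, or localization operator, $M_\Omega=V_g^*\chi_\Omega V_g$
\cite{da88}. The theory of phase-space covers of D\"orfler and Gr\"ochenig
\cite{dogr11} and Romero \cite{ro12} treats such operators as the pieces of
phase-space, and characterizes coorbit spaces by means of families of them. The
identification of a region with its multiplier is imperfect, because
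$\chi_\Omega V_gf$ is in general not the transform of a vector. A basic measure
of the imperfection is the spectral gap
\[
1-\norm{M_\Omega}=\inf_{\norm f=1}\int_{\Gc\setminus\Omega}\abs{V_gf}^2 .
\]
It is the least energy that a vector must have outside $\Omega$, and it governs
the stability of a cover that misses $\Omega$. Since the trace of $M_\Omega$ is
$\abs\Omega$, the gap is at least $1-\abs\Omega$. The difficulty lies with sets
of large measure, which may be unbounded and have any fine structure.

In this article we determine how small the gap can be. We prove that, if $\Gc$
has dimension $2d$, then
\begin{equation}\label{eq_main}
\norm f^2\le C_d\exp\big(C_d\abs\Omega^{1/d}\big)
\int_{\Gc\setminus\Omega}\abs{V_gf}^2,\qquad (f\in\HH),
\end{equation}
for \emph{every} set $\Omega$ of finite measure and \emph{every} window $g$, with
a constant that depends only on $d$. We do this for the short-time Fourier
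transform on $\Rst^d$ (Theorem \ref{th_stft}), for all irreducible
representations of simply connected nilpotent Lie groups that are
square-integrable modulo the center (Theorem \ref{th_nil}), and for the
connected affine and shearlet groups (Theorem \ref{th_wav}). Gaussians show that
the exponent $1/d$ cannot be lowered. Gaussians are nevertheless not the
extremizers: on the line they can be beaten whenever $\abs\Omega>4$ (Proposition
\ref{prop_gauss}).

That the gap is positive follows from the theorems of Jaming \cite{ja98}, Janssen
\cite{jan98} and Wilczok \cite{wi00} for the short-time Fourier transform, and
of Wilczok for wavelets. These are analogues of the results of Benedicks
\cite{be85} and Amrein and Berthier \cite{ambe77}, and give no rate. The
quantitative estimates for general windows that we know of concern the
short-time Fourier transform. They apply a Fourier uncertainty principle in
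$\Rst^{2d}$ to an auxiliary function, and have $\abs\Omega^2$, or a quantity
involving the mean width of $\Omega$, in place of $\abs\Omega^{1/d}$ (see
\cite{ja07,fega10}). Exact results are available for the windows that make
$V_gf$ essentially holomorphic: Nicola and Tilli \cite{niti22} treated the
Gaussian, and Ramos and Tilli \cite{rati23} and Kulikov \cite{ku22} the Cauchy
wavelets. Recent work on other aspects of the spectrum of $M_\Omega$ includes
\cite{mrsv26,nrt26,ra26}. Lieb's inequalities \cite{li90} hold for all windows,
but do not control small tails.

The corresponding problem for the Fourier transform is to find the best constant
in
\begin{equation}\label{eq_pair}
\norm f_2^2\le C(S,\Sigma)\Big(\int_{\Rst^d\setminus S}\abs f^2
+\int_{\Rst^d\setminus\Sigma}\abs{\hat f}^2\Big),\qquad (f\in L^2(\Rst^d)).
\end{equation}
Nazarov \cite{na93} proved that for $d=1$ one can take $Ce^{C\abs S\abs\Sigma}$.
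Jaming \cite{ja07} extended that bound to all dimensions and conjectured that the
correct one is $C\exp(C(\abs S\abs\Sigma)^{1/d})$, which follows from his
estimates when one of the sets is convex. We prove \eqref{eq_pair} with constant
$4\exp(C_d(\abs S\abs\Sigma)^{1/2})$ for all $d\ge2$ (Theorem \ref{th_fourier}).
This settles the conjecture for $d=2$. For $d\ge3$ we do not settle it, although
\eqref{eq_main} implies it for sets with small difference sets (Proposition
\ref{prop_sumset}).

The article is organized as follows. Section \ref{sec_prelim} collects the tools,
of which the only deep one is Nazarov's inequality on the line. Section
\ref{sec_model} describes a model in which phase-space is obtained from a smaller
one by adding two variables, and Section \ref{sec_main} proves the main estimate
in that model. Slicing the transform and applying an uncertainty principle to
each slice is a familiar idea (see \cite{wi00}, and \cite{me06} for finite
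groups). The new point is that the slices yield a \emph{quadratic} inequality,
$\tau\le\Psi(\tau^2+\eps)$, between the energy $\eps$ outside $\Omega$ and a
quantity $\tau$ that moves continuously from $1$ to $0$. This is only possible if
$\eps\ge(2\Psi)^{-2}$. Section \ref{sec_dil} adapts the estimate to dilations.
Section \ref{sec_fourier} treats the Fourier transform, where there is no
quadratic gain and we sum over dyadic scales instead. Section \ref{sec_app}
contains the concrete results, including their consequences for coorbit spaces.

\section{Preliminaries}\label{sec_prelim}
\subsection{Notation}
The measure of a set $E$ is $\abs E$, its complement is $E^c$ and its
characteristic function is $\chi_E$. Subsets of a product space are taken to be
measurable for the product $\sigma$-algebra, which can be arranged by changing
them on null sets. The Fourier transform is
$\hat h(\xi)=\int h(t)e^{-2\pi it\xi}dt$. The symbol $C_d$ denotes a constant that
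depends only on $d$ and may change from one occurrence to the next. We regard
$\Rst^0$ as a point of measure one.

\subsection{Rearrangements}
For a non-negative $h\in L^1(\Rst^m)$ and $\mu>0$, let
$h^*(\mu):=\inf\{c\ge0:\abs{\{h>c\}}\le\mu\}$. This function is non-increasing and
has the same integral as $h$. Consequently, for all $\mu,\lambda>0$,
\begin{equation}\label{eq_rearr}
\abs{\{h>h^*(\mu)\}}\le\mu,\qquad
\sum_{k\in\Zst}\lambda2^k\,h^*(\lambda2^k)\le2\int h .
\end{equation}
The \emph{tail function} of a probability density $p$ on $\Rst$ is
\[
\tau_p(\mu):=\min_{\abs E\le\mu}\int_{E^c}p=\int_\mu^\infty p^*,\qquad(\mu\ge0).
\]
It is continuous, $\tau_p(0)=1$, and $\tau_p(\mu)\to0$ as $\mu\to\infty$.

\begin{lemma}\label{lemma_conv}
Let $p,q$ be probability densities on $\Rst$ and let $\abs E\le\mu$. Then
\[
\int_{E^c}\int_\Rst p(t)q(t-x)\,dt\,dx\ge\max\{\tau_p(\mu),\tau_q(\mu)\}.
\]
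\end{lemma}
\begin{proof}
For every $t$ we have $\int_{E^c}q(t-x)dx\ge\tau_q(\mu)$, and we integrate this
against $p$. The bound by $\tau_p(\mu)$ follows in the same way after
substituting $t=u+x$.
\end{proof}

\subsection{Nazarov's inequality}
We use the following theorem from \cite{na93}. There is an absolute constant
$\kappa\ge2$ such that, for all $S,\Sigma\subseteq\Rst$ of finite measure and all
$h\in L^2(\Rst)$,
\begin{equation}\label{eq_naz}
\norm h_2^2\le\kappa e^{\kappa\abs S\abs\Sigma}
\Big(\int_{S^c}\abs h^2+\int_{\Sigma^c}\abs{\hat h}^2\Big).
\end{equation}
By reflection, the same holds for the inverse Fourier transform. In Section
\ref{sec_fourier} we will need a version whose constant vanishes with
$\abs S\abs\Sigma$.

\begin{lemma}\label{lemma_exact}
Suppose that \eqref{eq_naz} holds on $\Rst^m$ with some constant $\kappa_m\ge1$ in
place of $\kappa$. Then there is a constant $a$, depending only on $\kappa_m$,
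such that for all $S,\Sigma\subseteq\Rst^m$ of finite measure and all
$h\in L^2(\Rst^m)$ vanishing outside $S$,
\[
4\int_\Sigma\abs{\hat h}^2\le\big(e^{a\abs S\abs\Sigma}-1\big)
\int_{\Sigma^c}\abs{\hat h}^2 .
\]
\end{lemma}
\begin{proof}
Let $t:=\abs S\abs\Sigma$. We have
$\int_\Sigma\abs{\hat h}^2\le\abs\Sigma\norm h_1^2\le t\norm{\hat h}_2^2$. If
$t\le1/2$, this gives $\int_\Sigma\abs{\hat h}^2\le2t\int_{\Sigma^c}\abs{\hat h}^2$,
and any $a\ge8$ works. If $t>1/2$ we use the hypothesis, since
$4\kappa_me^{\kappa_mt}\le e^{at}-1$ for $a\ge\kappa_m+2\log(5\kappa_m)$.
\end{proof}

\subsection{Hardy functions}
Let $\Pc_y$ be the Poisson kernel of the upper half-plane. It is a probability
density with $\widehat{\Pc_y}(v)=e^{-2\pi y\abs v}$. If $h\in L^2(\Rst)$ and
$\hat h$ vanishes on $(-\infty,0)$, then
$\log\abs{\Pc_y*h}\le\Pc_y*\log\abs h$ (see \cite[Section II.4]{ga81}). The next
lemma is a form of the classical two-constants estimate.

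\begin{lemma}\label{lemma_hardy}
Let $h$ be as above, let $E\subseteq\Rst$, $y>0$ and
$E':=\{\Pc_y*\chi_E>1/2\}$. Then $\abs{E'}\le2\abs E$ and, for $0<\delta\le1$,
\[
\int_{\Rst\setminus E'}\abs{\Pc_y*h}^2\le
\delta\norm h_2^2+\delta^{-1}\int_{E^c}\abs h^2 .
\]
\end{lemma}
\begin{proof}
The first claim is Chebyshev's inequality. Let
$\omega:=\delta\chi_E+\delta^{-1}\chi_{E^c}$. Outside $E'$ we have
$\Pc_y*\log\omega\ge0$, so that, by Jensen's inequality,
\[
\abs{\Pc_y*h}^2\le\exp\big(\Pc_y*\log(\omega\abs h^2)\big)
\le\Pc_y*(\omega\abs h^2).
\]
It remains to integrate.
\end{proof}

\section{The model for phase-space}\label{sec_model}
We first name the property that we want to prove.

\begin{definition}
Let $\Phi:[0,\infty)\to[1,\infty]$ be non-decreasing and let $\Xc$ be a measure
space. A function $u\in L^2(\Xc)$ is \emph{$\Phi$-spread} if
\[
\int_\Xc\abs u^2\le\Phi(\abs B)\int_{\Xc\setminus B}\abs u^2
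\]
for every set $B$ of finite measure with $\Phi(\abs B)<\infty$.
\end{definition}

This property depends only on $\abs u$. It is preserved by scalar multiples and
by measure-preserving changes of variables. We let $\Phi_0(b):=1$ for $b<1$ and
$\Phi_0(b):=\infty$ for $b\ge1$, so that every function on $\Rst^0$ is
$\Phi_0$-spread. For $d\ge1$ we let
\begin{equation}\label{eq_Phi}
\Phi_d(b):=k_d\exp(k_db^{1/d}),\qquad\text{where }k_0:=1,\quad
k_d:=4\kappa^2k_{d-1}^2 .
\end{equation}

In the model, phase-space is $\Xc\times\Rst\times\Rst$, and the function under
study is a one-dimensional Fourier transform of a family of functions on $\Xc$.
The ingredients are given by two assumptions.
\begin{itemize}
\item[(A1)]
\begin{itemize}
\item $\Xc$ is a $\sigma$-finite measure space.
\item $p,q$ are probability densities on $\Rst$.
\item $W:\Xc\times\Rst\times\Rst\to\bC$ is measurable and, for almost every
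$(t,x)$,
\begin{equation}\label{eq_marg}
\int_\Xc\abs{W(n,t,x)}^2dn=p(t)q(t-x).
\end{equation}
\item $\phi:\Rst\to\Rst$ is either $\phi(t)=t$ or $\phi(t)=e^t$.
\end{itemize}
\end{itemize}
Define $w(n,v,x)$ by $w(n,\phi(t),x)\sqrt{\phi'(t)}=W(n,t,x)$, with $w=0$ for
$v\notin\phi(\Rst)$. The function under study is
\begin{equation}\label{eq_F}
F(n,\xi,x):=\int_\Rst w(n,v,x)e^{2\pi i\xi v}dv,
\end{equation}
where the integral is understood in the $L^2$ sense. By \eqref{eq_marg}, all of
$W$, $w$ and $F$ have $L^2$ norm one. The second assumption plays the role of an
inductive hypothesis.
\begin{itemize}
\item[(A2)] We have an interval $G\subseteq\Rst$, a number $\ell>0$ and a
non-decreasing function $\Phi:[0,\infty)\to[1,\infty]$ such that
\begin{itemize}
\item $\phi'\le\ell$ on $G$,
\item $W(\cdot,t,x)$ is $\Phi$-spread for almost every $(t,x)\in G\times\Rst$.
\end{itemize}
\end{itemize}

\begin{rem}
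The simplest example is $\Xc=\Rst^0$, $\phi(t)=t$ and
$W(t,x)=f(t)\overline{g(t-x)}$. Then $F$ is the short-time Fourier transform on
the line, up to the sign of $\xi$.
\end{rem}

\section{Concentration of phase-space representations}\label{sec_main}
We can now prove the main abstract estimate.

\begin{theorem}\label{th_main}
Suppose that Assumptions (A1) and (A2) hold. Let $s,\theta>0$ be such that
\[
\Psi:=\kappa e^{2\kappa\ell\theta}\,\Phi(s/\theta)<\infty .
\]
Then, for every $\Omega\subseteq\Xc\times\Rst\times\Rst$ with $\abs\Omega\le s$,
\[
\int_{\Omega^c}\abs F^2\ge\frac1{4\Psi^2}-2\int_{G^c}p .
\]
\end{theorem}

\begin{proof}
Write $\eps:=\int_{\Omega^c}\abs F^2$, $\eta:=\int_{G^c}p$ and
$\tau:=\max\{\tau_p,\tau_q\}$. We will show that
\begin{equation}\label{eq_quad}
\tau(\mu)\le\Psi\big(\tau(\mu)^2+2\eta+\eps\big),\qquad(\mu>0).
\end{equation}
Fix $\mu>0$ and choose sets $I,J\subseteq\Rst$, of measure at most $\mu$, with
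$\int_{I^c}p=\tau_p(\mu)$ and $\int_{J^c}q=\tau_q(\mu)$. Consider the fibers
$\Omega_{n,x}:=\{\xi:(n,\xi,x)\in\Omega\}$ and the exceptional sets
\[
B_x:=\{n\in\Xc:\abs{\Omega_{n,x}}>\theta/\mu\},\qquad
E:=\{x\in\Rst:\abs{B_x}>s/\theta\}.
\]
By Chebyshev's inequality $\int\abs{B_x}dx\le s\mu/\theta$, and therefore
$\abs E\le\mu$.

We first use the variable $t$. The set
$S_x:=\phi\big(G\cap(I\cup(J+x))\big)$ has measure at most $2\ell\mu$. Hence
$\abs{S_x}\abs{\Omega_{n,x}}\le2\ell\theta$ for $n\notin B_x$. For almost every
such pair $(n,x)$, Nazarov's inequality \eqref{eq_naz} applied to $w(n,\cdot,x)$
gives
\[
\int_\Rst\abs{W(n,t,x)}^2dt\le\kappa e^{2\kappa\ell\theta}
\Big(\int_{\phi(t)\notin S_x}\abs{W(n,t,x)}^2dt
+\int_{\xi\notin\Omega_{n,x}}\abs{F(n,\xi,x)}^2d\xi\Big).
\]
If $\phi(t)\notin S_x$, then either $t\notin G$, or both $t\notin I$ and
$t-x\notin J$. By \eqref{eq_marg}, the integral of $\abs W^2$ over the first of
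these regions is $\eta$, and over the second it is $\tau_p(\mu)\tau_q(\mu)$.
Integrating over $n\notin B_x$ and $x\in\Rst$ we obtain
\begin{equation}\label{eq_rows}
\int_\Rst\int_{B_x^c}\int_\Rst\abs{W(n,t,x)}^2dt\,dn\,dx
\le\kappa e^{2\kappa\ell\theta}\big(\tau(\mu)^2+\eta+\eps\big).
\end{equation}

We now use the variable $n$. For $x\notin E$ we have $\abs{B_x}\le s/\theta$. By
(A2), for almost every $(t,x)\in G\times E^c$,
\[
p(t)q(t-x)\le\Phi(s/\theta)\int_{B_x^c}\abs{W(n,t,x)}^2dn .
\]
We integrate this over $G\times E^c$ and use Lemma \ref{lemma_conv} and
\eqref{eq_rows}:
\[
\tau(\mu)\le\int_{E^c}\int_\Rst p(t)q(t-x)\,dt\,dx
\le\eta+\Psi\big(\tau(\mu)^2+\eta+\eps\big).
\]
Since $\Psi\ge1$, this proves \eqref{eq_quad}.

The function $\tau$ is continuous, starts at $1$ and tends to $0$. Hence there is
$\mu>0$ with $\tau(\mu)=1/(2\Psi)$. For that value, \eqref{eq_quad} reads
$2\eta+\eps\ge1/(4\Psi^2)$.
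\end{proof}

For $\phi(t)=t$ the theorem yields the following inductive step.

\begin{prop}\label{prop_step}
Let $d\ge1$. Suppose that (A1) holds with $\phi(t)=t$, and that $W(\cdot,t,x)$ is
$\Phi_{d-1}$-spread for almost every $(t,x)$. Then $F$ is $\Phi_d$-spread.
\end{prop}
\begin{proof}
Sets of measure zero need no discussion. Given $\Omega$ with $s:=\abs\Omega>0$,
we apply Theorem \ref{th_main} with $G=\Rst$, $\ell=1$ and $\theta=2s^{1/d}$. If
$d=1$, then $\Phi_0(s/\theta)=1$ and
$4\Psi^2=4\kappa^2e^{8\kappa s}\le\Phi_1(s)$. If $d\ge2$, then
$s/\theta\le s^{(d-1)/d}$ and
\[
4\Psi^2\le4\kappa^2k_{d-1}^2\exp\big((8\kappa+2k_{d-1})s^{1/d}\big)
\le\Phi_d(s).\qedhere
\]
\end{proof}

\section{The case of dilations}\label{sec_dil}
When $\phi(t)=e^t$ the interval $G$ is bounded above, and the term $\int_{G^c}p$
in Theorem \ref{th_main} may well exceed the main term. However, in this case $F$
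extends analytically in the variable $\xi$. Moving $\xi$ into the upper
half-plane damps the offending part of $p$.

\begin{theorem}\label{th_dil}
Suppose that (A1) holds with $\phi(t)=e^t$, and let $L>0$ satisfy
$\int_{e^t\le L}p\ge1/2$. Suppose that (A2) holds with $G=\{t:e^t\le2L\}$ and
$\ell=2L$. Let $s,\theta>0$ be such that
\[
\Psi:=\kappa e^{4\kappa L\theta}\,\Phi(2s/\theta)<\infty .
\]
Then $\int_{\Omega^c}\abs F^2\ge(32\Psi^2)^{-4}$ for every $\Omega$ with
$\abs\Omega\le s$.
\end{theorem}
\begin{proof}
Let $\eps:=\int_{\Omega^c}\abs F^2$ and $\rho:=(32\Psi^2)^{-1}$, and define $y>0$
by $e^{-4\pi yL}=\rho$. By the choice of $L$,
\[
m:=\int_\Rst e^{-4\pi ye^t}p(t)dt\ge\rho/2 .
\]
The function $W':=m^{-1/2}e^{-2\pi ye^t}W$ satisfies (A1) and (A2), with $p$
replaced by $p':=m^{-1}e^{-4\pi ye^t}p$. Moreover,
$\int_{G^c}p'\le\rho^2/m\le2\rho$. The function associated with $W'$ by
\eqref{eq_F} is
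\[
F'(n,\cdot,x)=m^{-1/2}\,\Pc_y*F(n,\cdot,x).
\]
Let $\Omega'$ be the set with fibers
$\Omega'_{n,x}:=\{\Pc_y*\chi_{\Omega_{n,x}}>1/2\}$. The Fourier transform of
$F(n,\cdot,x)$ vanishes on the negative axis, so Lemma \ref{lemma_hardy} applies
in each fiber. Taking $\delta=\rho^2$ and integrating in $(n,x)$, we get
$\abs{\Omega'}\le2s$ and
\[
\int_{(\Omega')^c}\abs{F'}^2\le\frac2\rho\big(\rho^2+\rho^{-2}\eps\big).
\]
By Theorem \ref{th_main}, the left-hand side is at least
$1/(4\Psi^2)-4\rho=4\rho$. Hence $\eps\ge\rho^4$.
\end{proof}

\section{The case of the Fourier transform}\label{sec_fourier}
The Fourier transform of a single function does not have the product structure
\eqref{eq_marg}. We replace the quadratic inequality with a chain of linear ones.
Its cost is summable because the exponent in Nazarov's inequality is linear in
the measure.

\begin{theorem}\label{th_fourier}
Let $d\ge2$. For all $S,\Sigma\subseteq\Rst^d$ of finite measure and all
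$f\in L^2(\Rst^d)$,
\[
\norm f_2^2\le4\exp\big(C_d\sqrt{\abs S\abs\Sigma}\big)
\Big(\int_{S^c}\abs f^2+\int_{\Sigma^c}\abs{\hat f}^2\Big).
\]
\end{theorem}
\begin{rem}
For $d=2$ the exponent is optimal. Indeed, let $f=2^{1/2}e^{-\pi\abs x^2}$ and let
$S=\Sigma$ be the disc of radius $R$ centered at the origin. Then both tails
equal $e^{-2\pi R^2}=\exp(-2\sqrt{\abs S\abs\Sigma})$.
\end{rem}
\begin{proof}
We use induction on $d$. By \eqref{eq_naz} and the inductive hypothesis, Lemma
\ref{lemma_exact} is available on $\Rst$ and on $\Rst^{d-1}$. Let $a$ be a
constant that works for both. We may assume that $\abs S\abs\Sigma>0$.

Write the points of $\Rst^d$ as $(x,y)\in\Rst\times\Rst^{d-1}$. Let
$\mathcal F_1,\mathcal F_2$ be the Fourier transforms in these two groups of
variables, and consider the following functions of $(\xi,y)$:
\[
u:=\mathcal F_1f,\qquad u_1:=\mathcal F_1(\chi_Sf),\qquad
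u_2:=\mathcal F_2^{-1}(\chi_\Sigma\hat f).
\]
The sum of the two tails in the statement is
$\eps:=\norm{u-u_1}_2^2+\norm{u-u_2}_2^2$. Let
\[
\alpha(y):=\abs{\{x:(x,y)\in S\}},\qquad
\beta(\xi):=\abs{\{\eta:(\xi,\eta)\in\Sigma\}}.
\]
Then $u_1(\cdot,y)$ is the Fourier transform of a function supported on a set of
measure $\alpha(y)$. Similarly, $u_2(\xi,\cdot)$ is the Fourier transform of a
function supported on a set of measure $\beta(\xi)$.

Put $\lambda:=(\abs\Sigma/\abs S)^{1/2}$ and, for $k\in\Zst$,
\[
A_k:=\{\beta>\beta^*(\lambda2^k)\}\subseteq\Rst,\qquad
B_k:=\{\alpha>\alpha^*(2^k)\}\subseteq\Rst^{d-1}.
\]
These sets increase with $k$, and $\abs{A_k}\le\lambda2^k$, $\abs{B_k}\le2^k$. The
sets $Q_k:=A_k^c\times B_k^c$ and $Q_k':=A_{k+1}^c\times B_k^c$ form a decreasing
chain, $Q_k\supseteq Q_k'\supseteq Q_{k+1}$. We also let
\[
t_k:=\lambda2^{k+1}\alpha^*(2^k),\qquad t_k':=2^{k+1}\beta^*(\lambda2^{k+1}).
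\]
By \eqref{eq_rearr},
\begin{equation}\label{eq_cost}
\sum_k(t_k+t_k')\le4\lambda\abs S+2\lambda^{-1}\abs\Sigma
=6\sqrt{\abs S\abs\Sigma}.
\end{equation}

For $y\notin B_k$ we have $\alpha(y)\abs{A_{k+1}}\le t_k$. We apply Lemma
\ref{lemma_exact} to each $u_1(\cdot,y)$ and integrate over $y\notin B_k$. This
gives
\[
2\int_{A_{k+1}\times B_k^c}\abs{u_1}^2\le\frac{e^{at_k}-1}2\int_{Q_k'}\abs{u_1}^2
\le(e^{at_k}-1)\Big(\eps+\int_{Q_k'}\abs u^2\Big).
\]
Since $Q_k\setminus Q_k'\subseteq A_{k+1}\times B_k^c$ and
$\abs u^2\le2\abs{u_1}^2+2\abs{u-u_1}^2$, it follows that
\begin{equation}\label{eq_ch1}
\eps+\int_{Q_k}\abs u^2\le e^{at_k}\Big(\eps+\int_{Q_k'}\abs u^2\Big)
+2\int_{Q_k\setminus Q_k'}\abs{u-u_1}^2 .
\end{equation}
For $\xi\notin A_{k+1}$ we have $\beta(\xi)\abs{B_{k+1}}\le t_k'$. The same
argument, applied to each $u_2(\xi,\cdot)$, gives
\begin{equation}\label{eq_ch2}
\eps+\int_{Q_k'}\abs u^2\le e^{at_k'}\Big(\eps+\int_{Q_{k+1}}\abs u^2\Big)
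+2\int_{Q_k'\setminus Q_{k+1}}\abs{u-u_2}^2 .
\end{equation}

The last terms of \eqref{eq_ch1} and \eqref{eq_ch2} are integrals over pairwise
disjoint sets, so their sum over all $k$ is at most $2\eps$. Combining the two
inequalities for $-j\le k<j$ and using \eqref{eq_cost}, we obtain
\[
\int_{Q_{-j}}\abs u^2\le\exp\big(6a\sqrt{\abs S\abs\Sigma}\big)
\Big(3\eps+\int_{Q_j}\abs u^2\Big).
\]
Let $j\to\infty$. The sets $\bigcap_kA_k$ and $\bigcap_kB_k$ are null, so the
left-hand side tends to $\norm u_2^2=\norm f_2^2$. Since $\alpha^*(2^j)\to0$, we
have $\alpha(y)=0$ on $\bigcap_jQ_j$, and hence $u_1=0$ almost everywhere on that
set. Therefore $\lim_j\int_{Q_j}\abs u^2\le\eps$, and the theorem follows.
\end{proof}

\section{Applications}\label{sec_app}
\subsection{Time-frequency decompositions}
The short-time Fourier transform of $f\in L^2(\Rst^d)$ with window
$g\in L^2(\Rst^d)$ is
\[
\stft_gf(x,\xi):=\int_{\Rst^d}f(t)\overline{g(t-x)}e^{-2\pi it\xi}dt,
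\qquad(x,\xi\in\Rst^d).
\]
It satisfies $\norm{\stft_gf}_2=\norm f_2\norm g_2$ (see \cite{gr01}).

\begin{theorem}\label{th_stft}
Let $d\ge1$ and let $k_d$ be given by \eqref{eq_Phi}. For all
$f,g\in L^2(\Rst^d)$ and all $\Omega\subseteq\Rst^{2d}$ of finite measure,
\[
\norm f_2^2\norm g_2^2\le k_d\exp\big(k_d\abs\Omega^{1/d}\big)
\int_{\Omega^c}\abs{\stft_gf}^2 .
\]
\end{theorem}
\begin{rem}
The exponent is optimal. For $f=g=2^{d/4}e^{-\pi\abs t^2}$ we have
$\abs{\stft_gf(z)}^2=e^{-\pi\abs z^2}$. If $\Omega$ is a ball centered at the
origin and $r:=(d!\abs\Omega)^{1/d}$, the energy outside $\Omega$ is
$e^{-r}\sum_{j<d}r^j/j!\le2^de^{-r/2}$.
\end{rem}
\begin{proof}
We show by induction on $d\ge0$ that $\stft_gf$ is $\Phi_d$-spread. The case
$d=0$ is trivial. Let $d\ge1$ and $\norm f_2=\norm g_2=1$. For $t\in\Rst$, write
$f_t:=f(\cdot,t)$ and $g_t:=g(\cdot,t)$, which are functions on $\Rst^{d-1}$. Let
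$\Xc:=\Rst^{2d-2}$ and
\[
W(n,t,x):=\stft_{g_{t-x}}f_t(n),\qquad p(t):=\norm{f_t}_2^2,\qquad
q(t):=\norm{g_t}_2^2 .
\]
Then (A1) holds with $\phi(t)=t$, and almost every $W(\cdot,t,x)$ is
$\Phi_{d-1}$-spread by the inductive hypothesis. By Fubini's theorem, for
$n=(x',\xi')$,
\[
F(n,\xi,x)=\stft_gf\big((x',x),(\xi',-\xi)\big).
\]
Hence Proposition \ref{prop_step} applies.
\end{proof}

\begin{rem}
Lieb \cite{li90} proved that $\int\abs{\stft_gf}^r\ge(2/r)^d$ for unit vectors
and $1\le r\le2$. By Theorem \ref{th_stft} this persists, up to a constant, for
$0<r<1$. Indeed, let $I:=\int\abs{\stft_gf}^r$ be finite. Since
$\abs{\stft_gf}\le1$, we have $I\ge1$. The set
$\Omega:=\{\abs{\stft_gf}>e^{-1/r}\}$ has measure at most $eI$, and the energy
outside it is at most $e^{1-2/r}I$. Taking logarithms in Theorem \ref{th_stft}
gives $1/r\le C_dI^{1/d}$.
\end{rem}

For $d=1$ and a Gaussian window, the least energy outside a set of measure $s$ is
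exactly $e^{-s}$ \cite{niti22}. In view of Lieb's inequalities, one might expect
the same bound for all windows. This is false.

\begin{prop}\label{prop_gauss}
For every $s>4$ there are unit vectors $f,g\in L^2(\Rst)$ and a set
$\Omega\subseteq\Rst^2$ with $\abs\Omega=s$ such that
$\int_{\Omega^c}\abs{\stft_gf}^2<e^{-s}$.
\end{prop}
\begin{proof}
Write $\sqrt\pi(x+i\xi)=\sqrt t\,e^{i\vartheta}$, so that
$dx\,d\xi=dt\,d\vartheta/2\pi$. Let $h_n$ be the normalized Hermite functions. For
small $\delta>0$ put
\[
f:=\frac{h_0+\delta h_3}{\sqrt{1+\delta^2}},\qquad
g:=\frac{h_0-\delta h_3}{\sqrt{1+\delta^2}} .
\]
The formulas for $\stft_{h_m}h_n$ in terms of Laguerre polynomials
\cite[Section 1.9]{fo89} give
\[
\abs{\stft_gf}^2=e^{-t}\,\frac{(1+\delta u-\delta^2L_3)^2}{(1+\delta^2)^2}
=e^{-t}\big(1+2\delta u+\delta^2(u^2-2L_3-2)\big)+O(\delta^3),
\]
uniformly on bounded sets, where
\[
u(t,\vartheta):=\tfrac2{\sqrt6}\,t^{3/2}\cos3\vartheta,\qquad
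L_3(t)=1-3t+\tfrac32t^2-\tfrac16t^3 .
\]
The averages of $u$ and $u^2$ over $\vartheta$ are $0$ and $t^3/3$. In particular
$\Omega:=\{t<s+2\delta u(s,\vartheta)\}$ has measure $s$. The integral of
$\abs{\stft_gf}^2$ over the disc $\{t<s\}$ is, up to $O(\delta^3)$,
\[
1-e^{-s}+\delta^2\int_0^se^{-t}\big(\tfrac23t^3-3t^2+6t-4\big)dt
=1-e^{-s}-\delta^2e^{-s}\big(\tfrac23s^3-s^2+4s\big).
\]
Replacing the disc with $\Omega$ adds the average over $\vartheta$ of
\[
\int_s^{s+2\delta u(s,\vartheta)}e^{-t}(1+2\delta u)\,dt+O(\delta^3)
=e^{-s}\big(2\delta u(s,\vartheta)+2\delta^2u(s,\vartheta)^2\big)+O(\delta^3).
\]
That average is $\tfrac23\delta^2s^3e^{-s}+O(\delta^3)$. Therefore
\[
\int_\Omega\abs{\stft_gf}^2=1-e^{-s}+\delta^2e^{-s}s(s-4)+O(\delta^3),
\]
which exceeds $1-e^{-s}$ when $\delta$ is small.
\end{proof}

Theorem \ref{th_stft} also gives the exponent conjectured for \eqref{eq_pair} in
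every dimension, provided that the sets are measured through their difference
sets.

\begin{prop}\label{prop_sumset}
Let $S,\Sigma,S',\Sigma'\subseteq\Rst^d$ have finite measure, with
$S-S\subseteq S'$ and $\Sigma-\Sigma\subseteq\Sigma'$. Then \eqref{eq_pair} holds
with $C(S,\Sigma)=2\Phi_d(\abs{S'}\abs{\Sigma'})$.
\end{prop}
\begin{proof}
Let $\norm f_2=1$. If $x\notin S'$, then $t$ and $t-x$ cannot both lie in $S$.
Hence
\[
\int_{x\notin S'}\int\abs{\stft_ff(x,\xi)}^2d\xi\,dx
=\int_{x\notin S'}\int\abs{f(t)}^2\abs{f(t-x)}^2dt\,dx\le2\int_{S^c}\abs f^2 .
\]
Since $\abs{\stft_ff(x,\xi)}=\abs{\stft_{\hat f}\hat f(\xi,-x)}$, the integral over
$\xi\notin\Sigma'$ is likewise at most $2\int_{\Sigma^c}\abs{\hat f}^2$. We now
apply Theorem \ref{th_stft} with $\Omega=S'\times\Sigma'$.
\end{proof}

\subsection{Nilpotent groups}
Let $N$ be a connected, simply connected nilpotent Lie group and let $K$ be a
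closed, connected, normal subgroup. Let $\pi$ be an irreducible unitary
representation of $N$ that acts by scalars on $K$. The modulus of
$V_gf(x)=\ip f{\pi(x)g}$ is then a function on $\Gc:=N/K$. We say that $\pi$ is
\emph{square-integrable modulo $K$} if one of these functions is a non-zero
element of $L^2(\Gc)$. In that case, by the orthogonality relations (see
\cite{mowo73,cogr90}), there is a unique Haar measure on $\Gc$ such that
\begin{equation}\label{eq_orth}
\int_\Gc\abs{V_gf}^2=\norm f^2\norm g^2\qquad\text{for all }f,g.
\end{equation}

We use Kirillov's reduction \cite[Lemma 1.1.12, Proposition 2.3.4]{cogr90}.
Suppose that the Lie algebra $\mathfrak n$ of $N$ is non-abelian with center
$\Rst Z$, and that $\pi$ is irreducible and non-trivial on $\exp\Rst Z$. Then
there are $X,Y\in\mathfrak n$ with $[X,Y]=Z$ and $[\mathfrak n,Y]=\Rst Z$. The
centralizer $\mathfrak n_0$ of $Y$ is an ideal,
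$\mathfrak n=\mathfrak n_0\oplus\Rst X$, and $\pi$ is induced from an irreducible
representation $\sigma$ of $N_0:=\exp\mathfrak n_0$. Explicitly, $\pi$ acts on
$L^2(\Rst,\HH_\sigma)$ by
\begin{equation}\label{eq_ind}
\big(\pi(n\exp xX)g\big)(t)=\sigma(c_t(n))\,g(t-x),\qquad(n\in N_0),
\end{equation}
where $c_t(n):=\exp(-tX)\,n\exp(tX)$.

\begin{theorem}\label{th_nil}
Let $\pi$ be square-integrable modulo $K$, with Haar measure normalized by
\eqref{eq_orth}. Then $\Gc$ has even dimension $2d$, and every $\abs{V_gf}$ is
$\Phi_d$-spread. In particular, if $d\ge1$, then \eqref{eq_main} holds with
$C_d=k_d$.
\end{theorem}
\begin{proof}
We use induction on $\dim\Gc$. If $N=K$, then $\pi$ is a character and $\Gc$ is a
point of measure one. Suppose that $N\ne K$.

Let $K'$ be the group of all elements that act by scalars. The integrable
function $\abs{V_gf}^2$ is invariant under $K'/K$, so this group is compact. Since
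$\Gc$ has no non-trivial compact subgroups, $K'=K$. After dividing $N$ by the
identity component of $\ker\pi$, we may assume that $\ker\pi$ is discrete, and
hence that $\dim K\le1$. The center of $N$ has positive dimension and acts by
scalars, so it equals $K$. Thus Kirillov's reduction applies.

The subgroup $K_0:=\exp(\Rst Y+\Rst Z)$ is central in $N_0$ and is invariant under
every $c_t$. After multiplying $Y$ and $Z$ by the same non-zero number, we have
$\sigma(\exp(\xi Y+zZ))=e^{2\pi i(a\xi+z)}$ for some $a\in\Rst$. Let
$\Xc:=N_0/K_0$, with a Haar measure $dn$ and a Borel section $n\mapsto\dot n$.
The map
\[
(n,\xi,x)\mapsto\exp(\xi Y)\,\dot n\exp(xX)K
\]
identifies $\Xc\times\Rst\times\Rst$ with $\Gc$, and $dn\,d\xi\,dx$ with a Haar
measure. Let $f,g$ be unit vectors and put
\[
W(n,t,x):=\ip{f(t)}{\sigma(c_t(\dot n))g(t-x)} .
\]
Since $c_t(\exp\xi Y)=\exp(\xi Y-t\xi Z)$, Equation \eqref{eq_ind} gives
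\begin{equation}\label{eq_coef}
\big|V_gf\big(\exp(\xi Y)\,\dot n\exp(xX)\big)\big|
=\Big|\int_\Rst W(n,t,x)e^{2\pi i\xi t}dt\Big| .
\end{equation}

The automorphism of $\Xc$ induced by $c_t$ is unipotent and hence preserves $dn$.
Thus $\abs{W(\cdot,t,x)}$ is the modulus of a matrix coefficient of $\sigma$,
composed with a measure-preserving map. By \eqref{eq_coef} and Plancherel's
theorem, $W$ is square-integrable. Therefore $\sigma$ is square-integrable modulo
$K_0$. We normalize $dn$ so that $\sigma$ satisfies \eqref{eq_orth}. Then
\eqref{eq_marg} holds with $p(t)=\norm{f(t)}^2$ and $q(t)=\norm{g(t)}^2$, and
consequently $dn\,d\xi\,dx$ is the normalized Haar measure of $\Gc$. Since
$\dim\Xc=\dim\Gc-2$, the inductive hypothesis applies to the functions
$W(\cdot,t,x)$. The conclusion follows from \eqref{eq_coef} and Proposition
\ref{prop_step}.
\end{proof}

\subsection{Time-scale and shearlet decompositions}
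Let $d\ge1$ and let $\HH$ be the space of those $f\in L^2(\Rst^d)$ such that
$\hat f(\omega)=0$ for $\omega_1<0$. For $a>0$ and $r\in\Rst^{d-1}$, consider the
matrices
\[
A_a:=\begin{bmatrix}a&0\\0&\sqrt a\,I\end{bmatrix},\qquad
S_r:=\begin{bmatrix}1&r^T\\0&I\end{bmatrix}.
\]
Let $D_hf:=\abs{\det h}^{-1/2}f(h^{-1}\cdot)$ and $T_bf:=f(\cdot-b)$. The operators
$D_{A_a}D_{S_r}T_b$, with $b\in\Rst^d$, form a group $\Gc$ of dimension $2d$ that
acts on $\HH$. Its left Haar measure is $db\,dr\,da/a$. For $d=1$ this is the
affine group acting on the Hardy space, and for $d=2$ it is the connected
component of the shearlet group of \cite{dkst09}. We write
\[
V_gf(a,r,b):=\ip f{D_{A_a}D_{S_r}T_bg},\qquad
c_g:=\int_{\omega_1>0}\abs{\hat g(\omega)}^2\omega_1^{-d}\,d\omega .
\]

\begin{theorem}\label{th_wav}
Let $f,g\in\HH$, with $0<c_g<\infty$. For every $\Omega\subseteq\Gc$ of finite
measure,
\[
c_g\norm f_2^2\le C_d\exp\Big(C_d\big(\abs\Omega\,\norm g_2^2/c_g\big)^{1/d}\Big)
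\int_{\Omega^c}\abs{V_gf}^2 .
\]
\end{theorem}
\begin{rem}
The left-hand side equals $\norm{V_gf}_2^2$. If $\norm g_2=1$ and the Haar measure
is divided by $c_g$, the estimate becomes \eqref{eq_main}.
\end{rem}
\begin{rem}
For $d=1$ the exponent is optimal. Let $f=g$ be the Cauchy wavelet,
$\hat g(v)=v^{\nu/2}e^{-v}$ for $v>0$, and let $\Omega$ be a superlevel set of
$\abs{V_gg}$ with $\abs\Omega\norm g_2^2/c_g=s$. The proportion of the energy
outside $\Omega$ is $(1+s/\nu)^{-\nu}$ (see \cite{rati23}), which tends to
$e^{-s}$ as $\nu\to\infty$.
\end{rem}
\begin{proof}
We may assume that $\norm f_2=c_g=1$ and $\abs\Omega>0$. Write
$\omega=(v,\eta)\in\Rst\times\Rst^{d-1}$, $b=(\xi,b')$, $a=e^x$ and
$n=(r,b')\in\Xc:=\Rst^{2d-2}$. In these coordinates the Haar measure is
$dn\,d\xi\,dx$. For $v>0$ consider the following functions on $\Rst^{d-1}$:
\[
g_v(\eta):=\hat g(v,\eta),\qquad
f_{v,a}(\eta):=a^{-(d+1)/4}\hat f(v/a,\eta/\sqrt a).
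\]
By Plancherel's theorem, $V_gf$ is given by \eqref{eq_F}, where $w=0$ for $v\le0$
and
\[
w(n,v,x)=\int f_{v,a}(\eta-vr)\overline{g_v(\eta)}e^{2\pi ib'\eta}d\eta
=\overline{\stft_{f_{v,a}}g_v(vr,b')},\qquad(v>0).
\]
Let $\phi(t)=e^t$ and $W(n,t,x):=e^{t/2}w(n,e^t,x)$. The map
$(r,b')\mapsto(vr,b')$ has determinant $v^{d-1}$, and
$\norm{f_{v,a}}_2^2=a^{-1}\norm{\hat f(v/a,\cdot)}_2^2$. Hence \eqref{eq_marg}
holds with
\[
p(t):=e^{-(d-1)t}\norm{\hat g(e^t,\cdot)}_2^2,\qquad
q(t):=e^t\norm{\hat f(e^t,\cdot)}_2^2 .
\]
We have $\int p=c_g=1$, $\int q=\norm f_2^2=1$ and
$\int p(t)(e^t)^d\,dt=\norm g_2^2$. By Chebyshev's inequality, the number
$L:=(2\norm g_2^2)^{1/d}$ satisfies $\int_{e^t\le L}p\ge1/2$.

By Theorem \ref{th_stft}, or trivially if $d=1$, the function $W(\cdot,t,x)$ is
$\Phi$-spread for almost every $(t,x)$ with $e^t\le2L$, where
$\Phi(\mu):=\Phi_{d-1}((2L)^{d-1}\mu)$. We apply Theorem \ref{th_dil} with
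$s=\abs\Omega$ and $\theta=4s^{1/d}$. Then
\[
\Psi=\kappa\exp(16\kappa Ls^{1/d})\,
\Phi_{d-1}\big(\tfrac12(2Ls^{1/d})^{d-1}\big).
\]
The last factor is $1$ if $d=1$, and is at most $k_{d-1}\exp(2k_{d-1}Ls^{1/d})$
otherwise. Since $L^ds=2\abs\Omega\norm g_2^2$, the theorem follows.
\end{proof}

\begin{rem}
The proof uses that the frequencies lie in a half-space. We do not know whether
the estimate holds for wavelets with two-sided spectrum, or for all
square-integrable representations of solvable Lie groups.
\end{rem}

\subsection{Coorbit spaces}
Let $\pi$ be any of the representations in Theorems \ref{th_stft}, \ref{th_nil} and
\ref{th_wav}, with $d\ge1$. In the nilpotent case we regard it as a projective
representation of $\Gc$ by means of a Borel section. Let $g$ be a unit vector such
that $V_g$ is an isometry for a suitable normalization of the Haar measure, and
assume that $H:=\abs{V_gg}$ is integrable. The orthogonal projection onto the
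range of $V_g$ is
\[
PF(x)=\int_\Gc F(y)\ip{\pi(y)g}{\pi(x)g}\,dy .
\]
Its kernel has modulus $H(y^{-1}x)=H(x^{-1}y)$. Hence $P$ is an idempotent of norm
at most $\norm H_1$ on each $L^p(\Gc)$, $1\le p\le\infty$. Its range $\Ssp^p$ is the
image under $V_g$ of the coorbit space $\mathrm{Co}\,L^p$ \cite{fegr89}. As in
\cite{ro12}, the multiplier with symbol $m$ acts on $\Ssp^p$ by $F\mapsto P(mF)$.

\begin{theorem}\label{th_coorbit}
Let $\Omega\subseteq\Gc$ have finite measure and let $1\le p\le\infty$. The
multiplier with symbol $\chi_{\Omega^c}$ is invertible on $\Ssp^p$, and its inverse
has norm at most $C_d\norm H_1^2\exp(C_d\abs\Omega^{1/d})$.
\end{theorem}
\begin{proof}
Let $TF:=P(\chi_\Omega F)$, so that the multiplier is $I-T$. On $\Ssp^2$ the
operator $T$ is positive. By \eqref{eq_main}, $I-T$ has an inverse $R$ on $\Ssp^2$
with $\norm R\le C_d\exp(C_d\abs\Omega^{1/d})$.

Since $H\le1$ and $\norm H_2=1$, every Lebesgue norm of $H$ is at most
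$\norm H_1$. By H\"older's inequality, $\norm F_\infty\le\norm H_1\norm F_p$ on
$\Ssp^p$ and $\norm F_\infty\le\norm F_2$ on $\Ssp^2$. Consequently,
\[
\norm T_{\Ssp^p\to\Ssp^2}\le\norm H_1\abs\Omega^{1/2},\qquad
\norm T_{\Ssp^2\to\Ssp^p}\le\norm H_1\abs\Omega^{1/p}.
\]
Thus $I+T+TRT$ is bounded on $\Ssp^p$, with norm at most
$1+\norm H_1+\norm H_1^2\abs\Omega^{1/2+1/p}\norm R$. Its product with $I-T$, in
either order, is $I-T^2+T^2=I$. The power of $\abs\Omega$ is absorbed by enlarging
$C_d$.
\end{proof}

\begin{rem}
Suppose that $H$ and a partition of unity $\{\eta_\gamma\}_\gamma$ satisfy the
conditions (A2) and (B1) of \cite{ro12}. The proof of \cite[Theorem 4]{ro12}
requires of the symbol $m$ only that it be bounded and that its multiplier be
invertible. By Theorem \ref{th_coorbit}, that characterization of
$\mathrm{Co}\,L^p$ therefore holds for the cover
$\{\chi_{\Omega^c}\eta_\gamma\}_\gamma$, from which an arbitrary set of finite
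measure has been removed. Theorem \ref{th_coorbit} bounds the cost of recovering a
vector from the sum of the remaining pieces.
\end{rem}

\end{document}
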